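\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hs}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
\textbf{\Large Absence of ballistic spin transport in XXX higher spin,
XXZ and Hubbard chains by nonlocal conserved operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{30pt}

\begin{itemize}
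\item[] \textbf{Abstract}\,\,\, We prove that the spin Drude weight vanishes,
in zero magnetic field and at every positive or infinite temperature, for the
Heisenberg XXX chain and its integrable higher spin versions, for the spin-1/2
XXZ chain with $|\Delta|\geq1$, and for the Hubbard chain with $U\neq0$. The
charge Drude weight of the half-filled Hubbard chain vanishes as well. The
antiperiodic transfer matrix studied by separation of
variables in \cite{Nic} has among its coefficients a conserved operator which
converges, for long chains, to the L\'evy area of the spin fluctuation field.
In the XXZ chain its role is taken by the quantum group spin, which yields the
maximum of the integrated magnetization. A virial identity shows that neither
functional can be conserved when the Drude weight is positive. The proof uses
no string hypothesis and no classification of conserved charges.
\end{itemize}

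\tableofcontents

\section{Introduction}

We study spin transport at positive temperature in three families of
integrable chains: the Heisenberg XXX chain with its higher spin versions
\cite{KRS,Tak,Bab}, the spin-1/2 XXZ chain with anisotropy $|\Delta|\geq1$, and
the Hubbard chain. The ballistic part of the transport is measured by the Drude
weight, which is the long time average of the current autocorrelation function
of the infinite chain. Its relation to integrability was pointed out in
\cite{CZP}. By the Mazur inequality\footnote{See \cite{IP} for a proof of this
inequality in the infinite chain.} it is positive whenever the current overlaps
with a conserved charge, as happens in a magnetic field \cite{ZNP}. In zero
field the standard local charges have no such overlap, but this does not decide
the question. Indeed, for $\Delta=\cos(\pi l/m)\in(-1,1)$ there are further,
quasi-local charges which make the Drude weight positive at infinite
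temperature \cite{Pro,PI}.

For $|\Delta|\geq1$, and for the Hubbard chain, the Drude weight in zero field
is expected to vanish. This is supported by the thermodynamic Bethe ansatz
\cite{Zot,PSCC,CPC} and by generalized hydrodynamics
\cite{IDN1,IDN2}.\footnote{Other Bethe ansatz computations gave a positive
value, at $\Delta=1$ in \cite{BFKS} and for the half-filled Hubbard chain in
\cite{FK}. The analytical and numerical literature is reviewed in \cite{Rev}.}
These arguments rely on the string hypothesis and on assumptions about the
large scale dynamics. On the rigorous side, the Drude weight is known to be the
squared norm of the projection of the current on all extensive conserved
charges \cite{Doy}. This gives lower bounds, while an upper bound seems to
require a complete list of charges. To our knowledge the vanishing has not been
proven for any of the above chains, even at infinite temperature. We prove it
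for all of them and at all nonzero temperatures (Theorem \ref{main} and
Corollary \ref{charge}).

For the XXX and Hubbard chains we use the boundary conditions of
Niccoli's analysis of the antiperiodic higher spin chains
\cite{Nic}. Antiperiodic boundary conditions replace the rotation invariant
transfer matrix $\mathsf{A}+\mathsf{D}$ by $\mathsf{B}+\mathsf{C}$, formed from
the off-diagonal entries of the monodromy matrix. Sklyanin's separation of
variables \cite{Skl} then shows that, for generic inhomogeneities, this
commuting family distinguishes all the states. In particular it sees spin
degrees of freedom to which the periodic family is blind. We use $\mathsf{B}+\mathsf{C}$
at large spectral parameter; the separated basis itself is not
needed. A coefficient of $\mathsf{B}+\mathsf{C}$ is an exactly conserved
operator which, for long chains, depends only on the macroscopic spin profile,
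and does so nonlinearly. We show that a ballistic motion of the profile cannot
preserve such a functional.

Several other ingredients are known. The conserved operators are generators of
the Yangian symmetry \cite{Ber,UK} and, for the XXZ chain, of the quantum group
symmetry \cite{PS}. The relation between the quantum group spin and the maximum
of a path is known in the crystal limit and for quantum random walks
\cite{DJM,Bia}; here we need an operator norm estimate at fixed $q$. The
Gaussian limit of fluctuation operators goes back to \cite{GVV}, and our
estimate of their time evolution is close in spirit to \cite{Doy}. Quadratic
conserved operators were used in \cite{Pro2} for lower bounds on diffusion
constants. The picture of a magnetization pattern which is carried along
without being mixed is familiar from \cite{GV,KSPPI}. The main new step is the
virial identity of Section \ref{virial}, which turns one nonlinear conservation
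law into the vanishing of the Drude weight.

\section{Quantum chains at positive temperature}

\subsection{Hamiltonians}

Each site $n\in\mathbb{Z}$ carries a finite-dimensional space with spin
operators $\bS_n=(S^x_n,S^y_n,S^z_n)$. The Hamiltonian
$H=\sum_nh_{n,n+1}$ is one of the following, where $g\neq0$ is real.
\begin{itemize}
\item[\textsf{I)}] The spin-$s$ XXX chain, $2s\in\mathbb{Z}^{>0}$:
\begin{equation}
h_{n,n+1}=g\sum_{l=1}^{2s}\Big(1+\frac12+\dots+\frac1l\Big)P_l ,
\end{equation}
where $P_l$ projects on total spin $l$ of the two sites. For $s=1/2$ this is
$g\,\bS_n\cdot\bS_{n+1}$ up to a constant.
\item[\textsf{II)}] The spin-1/2 XXZ chain with $|\Delta|\geq1$:
\begin{equation}
h_{n,n+1}=g\,(S^x_nS^x_{n+1}+S^y_nS^y_{n+1}+\Delta S^z_nS^z_{n+1}).
\end{equation}
\item[\textsf{III)}] The Hubbard chain with $U\neq0$ and any chemical
potential $\mu$:
\begin{equation}
H=-\sum_{n,\sigma}(c^\dagger_{n\sigma}c_{n+1,\sigma}+\text{h.c.})
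+U\sum_nc^\dagger_{n\uparrow}c_{n\uparrow}c^\dagger_{n\downarrow}c_{n\downarrow}
-\mu\sum_{n,\sigma}c^\dagger_{n\sigma}c_{n\sigma}.
\end{equation}
Here $\bS_n=\frac12c_n^\dagger\boldsymbol{\sigma}c_n$. By the Jordan--Wigner
transformation we regard this as a nearest neighbour chain with local space
$\mathbb{C}^4$, the on-site terms being shared equally between two bonds.
\end{itemize}
In case \textsf{II}, a rotation of every second spin by $\pi$ around the $z$
axis changes $(g,\Delta)$ into $(-g,-\Delta)$ and fixes all the $S^z_n$. Since
$\Delta=1$ belongs to case \textsf{I}, we assume from now on that
$\Delta=(q+q^{-1})/2$ with $q>1$.

In all cases $h$ is a real matrix in a basis where $S^z$ is diagonal. It is
invariant under the rotations around the $z$ axis and under the rotation by
$\pi$ around the $x$ axis. In cases \textsf{I} and \textsf{III} it is invariant
under all rotations. We shall use the spin components
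$a\in\mathcal{I}$, where $\mathcal{I}=\{y,z\}$ in cases \textsf{I} and
\textsf{III}, and $\mathcal{I}=\{z\}$ in case \textsf{II}. They satisfy
\begin{equation}\label{cont}
i[H,S^a_n]=j^a_{n-1}-j^a_n,\qquad j^a_n\equiv i[h_{n,n+1},S^a_{n+1}].
\end{equation}

\subsection{Equilibrium states}

Fix $\beta\in[0,\infty)$. Let $\tau_n$ be the translations, $\alpha_t$ the time
evolution of the infinite chain, and $\omega$ its unique KMS state at inverse
temperature $\beta$. This state has all the symmetries of $H$. For an operator
$A$ on two neighbouring sites, let $A_r(t)$ be its evolution under the bonds
within distance $r$ of these sites. Throughout, $C$ and $c$ are positive
constants which may change from line to line. We use three classical results.
\begin{itemize}
\item[(F1)] (Lieb--Robinson \cite{LR,BR}.) There is $v>0$ such that
$\|\alpha_t(A)-A_r(t)\|\leq Ce^{v|t|-r}\|A\|$ for real $t$.
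\item[(F2)] (Araki \cite{Ara}.) The function $\alpha_z(A)$ is entire. For
$|z|\leq\beta$ one has $\|\alpha_z(A)\|\leq C\|A\|$ and
$\|\alpha_z(A)-A_r(z)\|\leq Ce^{-r}\|A\|$.
\item[(F3)] (Araki \cite{Ara}.) If $B$ and $B'$ are supported in two half-lines
at distance $r$, then
$|\omega(BB')-\omega(B)\omega(B')|\leq Ce^{-cr}\|B\|\|B'\|$.
\end{itemize}
We also need finite chains with Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{n=1}^{N-1}h_{n,n+1}+b_N ,
\end{equation}
where $b_N$ is self-adjoint, acts on the sites $1$ and $N$, and is bounded
uniformly in $N$. We write $\langle O\rangle_N=\tr(\rho_NO)$, with $\rho_N$ the
normalized Gibbs matrix of $H_N$, and $O(t)=e^{itH_N}Oe^{-itH_N}$. The bound
(F1) also holds for this evolution, as long as the $r$-neighbourhood of $A$
avoids the sites $1$ and $N$.

\begin{lemma}\label{compare}
With constants independent of $N$:
\begin{itemize}
\item[\textsf{i)}] $\langle O^*O\rangle_N\leq C\,\omega(O^*O)$ for $O$
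supported in $[1,N]$;
\item[\textsf{ii)}] $|\langle O\rangle_N-\omega(O)|\leq Ce^{-cr}\|O\|$ for $O$
supported in $[r,N-r]$.
\end{itemize}
\end{lemma}

\begin{proof}
Adding $w=b_N-h_{0,1}-h_{N,N+1}$ to $H$ decouples $[1,N]$ from the rest of the
chain. Put
\[
\Gamma=1+\sum_{p\geq1}(-1)^p\int_{0\leq s_1\leq\dots\leq s_p\leq\beta/2}
\alpha_{is_1}(w)\cdots\alpha_{is_p}(w)\,ds .
\]
The perturbation theory of KMS states \cite[Section 5.4.1]{BR} gives
\[
\langle O\rangle_N=\omega(\Gamma^*O\Gamma)/\omega(\Gamma^*\Gamma),\qquad
\omega(\Gamma^*\Gamma)\geq e^{-\beta\|w\|}.
\]
It also shows that the GNS vector $\Gamma\Omega_\omega$ is fixed by the modular
conjugation $\mathcal{J}$. Since $w$ is a sum of a bounded number of products
of one-site operators, (F2) gives $\|\Gamma\|\leq C$. Now \textsf{i)} follows,
because $\Gamma\Omega_\omega=\mathcal{J}\Gamma\mathcal{J}\Omega_\omega$ and
$\mathcal{J}\Gamma\mathcal{J}$ commutes with $O$.

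By (F2), $\Gamma$ is within $Ce^{-\ell}$ of an operator $\Gamma_\ell$ supported
within distance $\ell$ of the two ends of the interval. Expanding in matrix
units, $\Gamma_\ell^*\Gamma_\ell$ is a sum of at most $e^{C\ell}$ products
$BB'$ of bounded operators, one near each end. Take $\ell$ equal to a small
fraction of $r$. Applying (F3) twice to each $\omega(BOB')$ and once to each
$\omega(BB')$ gives \textsf{ii)}.
\end{proof}

\subsection{The Drude weight}

Consider operators of zero mean which are local, or are integrals over bounded
time intervals of evolved local operators. By (F1) and (F3) the series
\begin{equation}
\hs{A}{B}\equiv\sum_{n\in\mathbb{Z}}\omega(A^*\tau_nB)
\end{equation}
converges for such operators. It defines a positive semi-definite form,
invariant under $\alpha_t$, for which all differences $\tau_1A-A$ are null.

By the spin symmetries $\omega(S^a_n)=0$. Complex conjugation preserves $H$ and
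$S^z_n$ and changes the sign of $j^z_n$. As $j^z_0$ commutes with the total
$S^z$, this gives $\omega(j^z_0)=0$ and $\hs{S^z_0}{j^z_0}=0$. By
(\ref{cont}), $\alpha_tS^a_0-S^a_0$ is null. Using the rotations, we obtain for
$a,b\in\mathcal{I}$
\begin{equation}\label{cov}
\hs{S^a_0}{S^b_0}=\chi\delta_{ab},\qquad
\hs{S^a_0}{\alpha_tj^b_0}=0,\qquad
\hs{j^a_0}{\alpha_tj^b_0}=\delta_{ab}\int e^{it\lambda}\,d\nu(\lambda).
\end{equation}
Here $\chi\geq0$, and $\nu$ is a finite positive measure, by Bochner's theorem.
The \textit{spin Drude weight} is\footnote{The singular part of the
conductivity is proportional to $\beta D$. The normalization (\ref{drude})
remains meaningful at $\beta=0$.}
\begin{equation}\label{drude}
D\equiv\lim_{T\to\infty}\frac1T\int_0^T\sum_{n\in\mathbb{Z}}
\omega\big(j^z_0\,\alpha_t(j^z_n)\big)\,dt=\nu(\{0\}).
\end{equation}

\begin{theorem}\label{main}
For the chains \textsf{I}, \textsf{II} and \textsf{III}, and for every
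$\beta\in[0,\infty)$, one has $D=0$.
\end{theorem}

The proof occupies Sections \ref{conserved}--\ref{virial}.

\begin{corollary}\label{charge}
For the Hubbard chain with $U\neq0$ at half filling, $\mu=U/2$, the Drude
weight of the charge current vanishes for every $\beta\in[0,\infty)$.
\end{corollary}

\begin{proof}
The transformation $c_{n\downarrow}\mapsto(-1)^nc^\dagger_{n\downarrow}$ maps
this chain to the half-filled chain with coupling $-U$. It exchanges the charge
current with twice the spin current.
\end{proof}

We write $j=j^z_0$ and $J_T=T^{-1}\int_0^T\alpha_t(j)\,dt$. By (\ref{cov}) and
dominated convergence, the quantity
\begin{equation}\label{delta}
\delta_T\equiv\sup_{s\in\mathbb{R}}\hs{\alpha_sJ_T-J_T}{\alpha_sJ_T-J_T}^{1/2}
+|\hs{J_T}{J_T}-D|+|\hs{j}{J_T}-D|
\end{equation}
is bounded and tends to zero as $T\to\infty$.

\section{Nonlocal conserved operators}\label{conserved}

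\subsection{Antiperiodic XXX higher spin and Hubbard chains}

In cases \textsf{I} and \textsf{III} we take $b_N=h_{N,N+1}$ in (\ref{HN}),
where an operator on the site $N+1$ means the same operator on the site $1$
conjugated by $e^{i\pi S^x_1}$. Thus
\begin{equation}\label{anti}
S^x_{N+1}=S^x_1,\qquad S^y_{N+1}=-S^y_1,\qquad S^z_{N+1}=-S^z_1 .
\end{equation}
In case \textsf{I} this is the antiperiodic chain of \cite{Nic}. With the Lax
operator $\mathsf{L}_{0n}(u)=u+\boldsymbol{\sigma}_0\cdot\bS_n$, its transfer
matrix has the expansion
\begin{equation}
\mathsf{B}(u)+\mathsf{C}(u)
=\tr_0\big[\sigma^x_0\,\mathsf{L}_{0N}(u)\cdots\mathsf{L}_{01}(u)\big]
=2u^{N-1}\sum_{n=1}^NS^x_n-2i\,u^{N-2}Q_N+\dots,
\end{equation}
where
\begin{equation}
Q_N\equiv\sum_{1\leq m<n\leq N}(\bS_m\times\bS_n)^x
=\sum_{m,n=1}^N\sgn(n-m)\,S^y_mS^z_n .
\end{equation}
The transfer matrix commutes with $H_N$, and hence so does $Q_N$. We give a
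direct proof, which also covers the Hubbard chain.

\begin{proposition}\label{area}
Let $N\geq3$. In case \textsf{I}, $Q_N$ commutes with $H_N$. In case
\textsf{III}, $Q_N+U^{-1}\sum_{n=1}^Nj^x_n$ commutes with $H_N$, where
$j^x_n=i[h_{n,n+1},S^x_{n+1}]$.
\end{proposition}

\begin{proof}
By (\ref{anti}), $(\bS_1\times\bS_n)^x=(\bS_n\times\bS_{N+1})^x$ for $n>1$. So
$Q_N$ has the same form when it is written on the sites $2,\dots,N+1$. Since
$h_{n,n+1}$ commutes with $\bS_n+\bS_{n+1}$, it follows that
\begin{equation}\label{HQ}
[H_N,Q_N]=\sum_{n=1}^N[h_{n,n+1},(\bS_n\times\bS_{n+1})^x].
\end{equation}
On two sites put $\bW=\bS_1-\bS_2$. Then
$[\bS_1\cdot\bS_2,\bW]=2i\,\bS_1\times\bS_2$.

In case \textsf{I}, $\bW$ is a vector operator which is odd under the exchange
of the sites. Its only nonzero blocks therefore connect total spins $l$ and
$l-1$. Between these spins the eigenvalues of $\bS_1\cdot\bS_2$ differ by $l$,
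and those of $h_{1,2}$ differ by $g/l$. Hence
$[h_{1,2},\bS_1\times\bS_2]=g\bW/2i$, and (\ref{HQ}) telescopes to a multiple
of $S^x_1-S^x_{N+1}=0$.

In case \textsf{III}, let $k$ be the hopping term of the two sites, $d$ their
number of doubly occupied sites, and $\bj=i[k,\bS_2]=-\frac i2[k,\bW]$. We
claim that
\begin{equation}\label{hub}
[k,\bS_1\times\bS_2]+[d,\bj]=0 .
\end{equation}
Both terms vanish unless there are exactly two particles, since otherwise
$\bS_1\times\bS_2=0$ and $d$ is a constant. With two particles, $k$ annihilates
the triplet, and it connects the singly occupied singlet with the doubly
occupied states. Also $\bW=\bW_++\bW_-$, where $\bW_+$ maps this singlet to the
triplet and $\bW_-$ does the opposite. Thus
\[
\bS_1\times\bS_2=\tfrac1{2i}(\bW_+-\bW_-),\qquad
\bj=-\tfrac i2(k\bW_--\bW_+k).
\]
The two terms of (\ref{hub}) are then $\pm\frac i2(k\bW_-+\bW_+k)$, which
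proves the claim.

By (\ref{HQ}) and (\ref{hub}), it remains to check that $\sum_nj^x_n$ commutes
with the total hopping term. At a fixed parity of the particle number, the
boundary condition reads $c_{N+1}=\pm i\sigma^xc_1$. The two operators are then
the second quantizations of multiples of $\sigma^x(\mathsf{s}-\mathsf{s}^{-1})$
and $\mathsf{s}+\mathsf{s}^{-1}$, where $\mathsf{s}$ is the twisted one-particle
shift. They commute because $\mathsf{s}$ commutes with $\sigma^x$.
\end{proof}

\subsection{Quantum group spin of the XXZ chain}

In case \textsf{II} we take $b_N=g(q-q^{-1})(S^z_1-S^z_N)/4$. Put
$S^z=\sum_{n=1}^NS^z_n$ and $[x]=(q^x-q^{-x})/(q-q^{-1})$. At infinite spectral
parameter the off-diagonal entries of the monodromy matrix yield the operator
\begin{equation}
E=\sum_{n=1}^Nq^{\sum_{m<n}S^z_m}\,S^+_n\,q^{-\sum_{m>n}S^z_m}
\end{equation}
and its adjoint. The operators $E$, $E^*$ and $S^z$ satisfy $[E,E^*]=[2S^z]$
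and define a $*$-representation of $U_q(sl_2)$ which commutes with $H_N$
\cite{PS}. The \textit{quantum group spin} $\Lambda\geq0$, defined by
\begin{equation}\label{cas}
[\Lambda+\tfrac12]^2=E^*E+[S^z+\tfrac12]^2,
\end{equation}
therefore commutes with $H_N$. We compare it with the diagonal operator
\begin{equation}
M\equiv\max_{0\leq n\leq N}G_n,\qquad
G_n\equiv\sum_{m\leq n}S^z_m-\sum_{m>n}S^z_m .
\end{equation}

\begin{proposition}\label{pitman}
For $N\geq2$ one has $\|\Lambda-M\|\leq C(\log N)^2$, where $C$ depends only
on $q$.
\end{proposition}

\begin{proof}
Let $\Pi_a$ and $\Theta_b$ be the spectral projections of $\Lambda$ and $M$,
where $a,b\in N/2+\mathbb{Z}$. We first show that
\begin{equation}\label{offdiag}
\|\Pi_a\Theta_b\|\leq CNq^{-|a-b|}.
\end{equation}

Let $a\geq b$. The $n$-th term of $E$ is $S^+_nq^{(G_{n-1}+G_n)/2}$, so
$\|E\Theta_b\|\leq Nq^b$. Moreover $|S^z|\leq M$, since $G_N=-G_0=S^z$. By
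(\ref{cas}), $\|[\Lambda+\frac12]\Theta_b\|\leq CNq^b$. As
$[a+\frac12]\geq cq^a$, this gives (\ref{offdiag}).

Let $a<b$. Since $\Theta_b\leq\sum_n\mathbf{1}_{G_n=b}$, it is enough to prove
for each $n$ that
\begin{equation}\label{cut}
\|\mathbf{1}_{G_n=b}\,\Pi_a\|^2\leq Cq^{2(a-b)}.
\end{equation}
Decompose the sites $m\leq n$, and separately the sites $m>n$, into orthogonal
irreducible representations. Both projections in (\ref{cut}) preserve the total
weight and each product $\mathrm{R}^{(l)}\otimes\mathrm{R}^{(r)}$ of
representations of spins $l$ and $r$. We may thus work in one such product,
where $\Pi_a$ is zero or projects on a single copy of $\mathrm{R}^{(a)}$.
Consider the second case. Using the indices $1$ and $2$ for the two factors, we
have $E=E_1q^{-S^z_2}+q^{S^z_1}E_2$. The partial quantum trace
\[
\Xi=\tr_2\big(q^{-2S^z_2}\,\Pi_a\big)
\]
commutes with $E_1$. Indeed, in the identity
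$\tr_2(q^{-S^z_2}[E,\Pi_a])=0$ the terms with $E_1$ give $[E_1,\Xi]$, and the
terms with $E_2$ cancel because $\Pi_a$ preserves the total weight. Being
self-adjoint and weight preserving, $\Xi$ is a scalar. Taking its trace against
$q^{-2S^z_1}$ gives $\Xi=[2a+1]/[2l+1]$.

Let $\xi$ be a unit weight vector in the range of $\Pi_a$. The condition
$G_n=b$ selects one pair of weights $(m_1,m_2)$ with $m_1-m_2=b$ and
$m_1\leq l$. Since $|\xi\rangle\langle\xi|\leq\Pi_a$, we get
\[
q^{-2m_2}\|\mathbf{1}_{G_n=b}\,\xi\|^2\leq\frac{[2a+1]}{[2l+1]}
\leq Cq^{2a-2m_1}.
\]
This proves (\ref{cut}), and hence (\ref{offdiag}).

Finally, $\Lambda-M=\sum_{e\in\mathbb{Z}}e\,O_e$ with
$O_e=\sum_a\Pi_a\Theta_{a-e}$. The terms of $O_e$ have mutually orthogonal
ranges and mutually orthogonal initial spaces. Hence
$\|O_e\|\leq\min(1,CNq^{-|e|})$, and the sum over $e$ gives the result.
\end{proof}

\section{Fluctuation fields}

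From now on $H_N$ is the Hamiltonian chosen in Section \ref{conserved}. We
work in the space of matrices with scalar product $(A,B)=\tr A^*B$, and we put
$\Omega=\rho_N^{1/2}$. Then $\|O\Omega\|^2=\langle O^*O\rangle_N$, and the
formula $\cU(t)O\Omega=O(t)\Omega$ defines a unitary group. If $F$ commutes
with $H_N$, then
\begin{equation}\label{right}
F\Omega=\Omega F,\qquad \|OF\Omega\|\leq\|F\|\,\|O\Omega\| .
\end{equation}

\subsection{Gaussian limit}

Let $\cT$ be the space of smooth compactly supported functions
$f:(0,1)\to\mathbb{R}^{\mathcal{I}}$. For $f\in\cT$ and large $N$ we define
\begin{equation}
X(f)=\frac1{\sqrt N}\sum_{n,a}f^a\big(\tfrac nN\big)S^a_n,\qquad
Y(f)=\sqrt N\sum_{n,a}\Big(f^a\big(\tfrac{n+1}N\big)
-f^a\big(\tfrac nN\big)\Big)j^a_n ,
\end{equation}
and $Y_T(f)=T^{-1}\int_0^TY(f)(t)\,dt$. By (\ref{cont}),
\begin{equation}\label{XY}
i[H_N,X(f)]=N^{-1}Y(f).
\end{equation}

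\begin{lemma}\label{wick}
Fix $T$. As $N\to\infty$, the expectation $\langle\,\cdot\,\rangle_N$ of any
product of operators $X(f)$, $Y(f)$, $Y_T(f)$ converges to the value given by
Wick's rule. The contraction of $X$ with $Y$ or $Y_T$ is zero, and
\begin{gather*}
\langle X(f_1)X(f_2)\rangle_N\to\chi\int f_1\cdot f_2,\qquad
\langle Y(f_1)Y(f_2)\rangle_N\to\hs{j}{j}\int f_1'\cdot f_2',\\
\langle Y(f_1)Y_T(f_2)\rangle_N\to\hs{j}{J_T}\int f_1'\cdot f_2',\qquad
\langle Y_T(f_1)Y_T(f_2)\rangle_N\to\hs{J_T}{J_T}\int f_1'\cdot f_2'.
\end{gather*}
\end{lemma}

\begin{proof}
By (F1) and Lemma \ref{compare}, we may use the state and the dynamics of the
infinite chain, with an error which is exponentially small in $N$. Consider the
truncated correlation function of $p$ operators among the translates of
$S^a_0$, $j^a_0$ and their time averages. By (F1) and (F3), it is exponentially
small in the largest gap between consecutive positions. It is therefore
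absolutely summable over $p-1$ of the positions. So the truncated functions of
the fields are $O(N^{1-p/2})$, and only $p=2$ survives. The two-point limits
follow from (\ref{cov}).
\end{proof}

Let $\cX$ be the real centred Gaussian field on $(0,1)$ with
$\E[\cX(f_1)\cX(f_2)]=\chi\int f_1\cdot f_2$. We write $\|\cdot\|_p$ for the
$L^p$ norms of its functionals. By a \textit{polynomial} $P$ we mean a real
polynomial in finitely many variables $\cX(f)$, $f\in\cT$. We denote by $P(X)$
the corresponding operator, with any fixed order of the factors. Lemma
\ref{wick} gives $\|P(X)\Omega\|\to\|P\|_2$. Polynomials are dense in $L^p$ for
$1\leq p<\infty$.

\subsection{Evolution over times proportional to the length}

Fix $f\in\cT$ and write $X$, $Y$, $Y_T$ for $X(f)$, $Y(f)$, $Y_T(f)$. For
$\varepsilon>0$ put
\begin{equation}
Z_\pm=X(\pm\varepsilon N)-X,\qquad Z=Z_++Z_- ,
\end{equation}
where the argument $\pm\varepsilon N$ is the time.

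\begin{proposition}\label{euler}
There are $C$ and $\varepsilon_0>0$, depending on $f$, such that for
$0<\varepsilon\leq\varepsilon_0$ and all $T>0$
\begin{align}
\limsup_{N\to\infty}\ \sup_{|s|\leq\varepsilon N}\|(Y_T(s)-Y_T)\Omega\|
&\leq C(\delta_T+\varepsilon),\label{e1}\\
\limsup_{N\to\infty}\|(Z_\pm\mp\varepsilon Y_T)\Omega\|
&\leq C\varepsilon(\delta_T+\varepsilon),\label{e2}\\
\limsup_{N\to\infty}\|Z\Omega\|&\leq C\varepsilon^2.\label{e3}
\end{align}
\end{proposition}

\begin{proof}
Choose $\varepsilon_0$ so that $4v\varepsilon_0$ is smaller than the distance
from the support of $f$ to $\{0,1\}$. By (F1) and Lemma \ref{compare}, we may
compute the norm in (\ref{e1}) in the infinite chain, uniformly in $s$. It is
enough to treat one component of $f$, say the $z$ component. We must then bound
$\omega(O^*O)$, where
\[
O=\sum_np_n\tau_nB,\qquad B=\alpha_sJ_T-J_T ,
\]
and the coefficients satisfy $\sum_np_n^2\leq C$ and
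$\sum_n(p_{n+1}-p_n)^2\leq CN^{-2}$. We have
\begin{equation}\label{fourier}
\omega(O^*O)=\int_{-\pi}^{\pi}|\hat p(k)|^2\varphi(k)\,\frac{dk}{2\pi},
\qquad\varphi(k)=\sum_ne^{ikn}\omega(B\,\tau_nB)\geq0 .
\end{equation}

For any finitely supported complex sequence $p$, the invariance of $\omega$ and
the triangle inequality give
\[
\omega(O^*O)\leq4\,\omega\Big(\big|\textstyle\sum_np_nj^z_n\big|^2\Big)
\leq C\sum_n|p_n|^2 .
\]
Hence $\varphi\leq C$, with $C$ independent of $s$ and $T$. Also
$\varphi(0)\leq\delta_T^2$ by (\ref{delta}).

Put $R=6v(\varepsilon N+T)$. By (F1) and (F3),
$|\omega(B\tau_nB)|\leq Ce^{-c|n|}$ for $|n|\geq R$. So $\varphi$ differs from a
trigonometric polynomial of degree at most $R$ by a function whose $C^2$ norm
tends to zero. Bernstein's inequality gives $\sup|\varphi''|\leq CR^2$ for
large $N$. Since $\varphi\geq0$, we have
$\varphi'(0)^2\leq2\varphi(0)\sup|\varphi''|$. Taylor's formula then yields
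\[
\varphi(k)\leq2\delta_T^2+CR^2k^2 .
\]
Inserting this in (\ref{fourier}) gives
$\omega(O^*O)\leq C(\delta_T^2+R^2/N^2)$, which proves (\ref{e1}).

By (\ref{XY}), $Z_\pm=N^{-1}\int_0^{\pm\varepsilon N}Y(s)\,ds$. Replacing $Y$
by $Y_T$ changes $Z_\pm\Omega$ by at most $2T\|Y\Omega\|/N$, which tends to
zero. Thus (\ref{e1}) implies (\ref{e2}). Adding the two cases of (\ref{e2})
and letting $T\to\infty$ gives (\ref{e3}).
\end{proof}

\begin{corollary}\label{chi}
If $D>0$, then $\chi>0$.
\end{corollary}

\begin{proof}
If $\chi=0$, then $\|Z_+\Omega\|\leq2\|X\Omega\|\to0$. By (\ref{e2}) and Lemma
\ref{wick},
$\hs{J_T}{J_T}\int|f'|^2\leq C(\delta_T+\varepsilon)^2$. Letting $T\to\infty$
and $\varepsilon\to0$ gives $D=0$.
\end{proof}

\section{Reconstruction of the conserved operators}

We now express the conserved operators in terms of the spin field alone. Assume
that $\chi>0$. Let $\Phi\in L^2$ be a functional of $\cX$. We say that a
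sequence of operators $F_N$ \textit{converges} to $\Phi$ if
\begin{equation}\label{conv}
\limsup_{N\to\infty}\|(F_N-P(X))\Omega\|\leq\|\Phi-P\|_2
\quad\text{for every polynomial }P .
\end{equation}
By the triangle inequality, it is enough to find polynomials for which both
sides of (\ref{conv}) are arbitrarily small.

\begin{proposition}\label{limit}
There are self-adjoint operators $A_N$ commuting with $H_N$ such that
$\sin(\theta A_N)$ converges to $\sin(\theta\cA)$ for every real $\theta$,
where
\begin{align}
\cA&=\int_0^1\!\!\int_0^1\sgn(t-s)\,d\cX^y(s)\,d\cX^z(t)
&&\text{in cases \textsf{I} and \textsf{III}},\label{levy}\\
\cA&=\max_{0\leq t\leq1}\cX(\mathbf{1}_{[0,t]})
&&\text{in case \textsf{II}}.\label{max}
\end{align}
\end{proposition}

\begin{proof}
\textit{Cases \textsf{I} and \textsf{III}.} Let $A_N$ be the conserved operator
of Proposition \ref{area} divided by $N$. For a bounded, Riemann integrable
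real kernel $\kappa$ on $[0,1]^2$, put
\[
A[\kappa]=\frac1{2N}\sum_{m,n=1}^N\kappa\big(\tfrac mN,\tfrac nN\big)
(S^y_mS^z_n+S^z_nS^y_m).
\]
Let $\kappa_0(s,t)=\sgn(t-s)$. Then $A_N=A[\kappa_0]$ in case \textsf{I}. In
case \textsf{III} the difference is $(UN)^{-1}\sum_nj^x_n$, and by Lemma
\ref{compare}\,\textsf{i)} it contributes $O(N^{-1/2})$ to $A_N\Omega$.

Expand $\omega(A[\kappa]^2)$ in truncated functions. The means and the
contractions $\omega(S^y_mS^z_n)$ vanish by symmetry. The remaining pairing is
at most $CN^{-2}\sum_{m,n}\kappa(\frac mN,\frac nN)^2$, and the truncated
four-point function contributes $O(N^{-1})$. By Lemma
\ref{compare}\,\textsf{i)} we conclude that
\begin{equation}\label{approx}
\limsup_{N\to\infty}\|(A_N-A[\kappa])\Omega\|\leq C\|\kappa_0-\kappa\|_{L^2}.
\end{equation}
Choose for $\kappa$ a finite sum of products of smooth compactly supported
functions which is close to $\kappa_0$ in $L^2$. Then $A[\kappa]=P_\kappa(X)$
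for a quadratic polynomial $P_\kappa$, and
$\|\cA-P_\kappa\|_2=\chi\|\kappa_0-\kappa\|_{L^2}$. The identity
\[
e^{i\theta A_N}-e^{i\theta A[\kappa]}
=i\int_0^\theta e^{i(\theta-s)A[\kappa]}(A_N-A[\kappa])\,e^{isA_N}\,ds
\]
and (\ref{right}) give
\begin{equation}\label{duh}
\|(\sin\theta A_N-\sin\theta A[\kappa])\Omega\|
\leq|\theta|\,\|(A_N-A[\kappa])\Omega\| .
\end{equation}
The law of $P_\kappa$ has a finite exponential moment. It is therefore
determined by its moments, and polynomials in one variable are dense in its
$L^2$ space. By Lemma \ref{wick}, the law of $A[\kappa]$ in the state
$\langle\,\cdot\,\rangle_N$ converges to it, with all moments. Hence, for every
polynomial $\pi$ in one variable,
\[
\|(\sin\theta A[\kappa]-\pi(A[\kappa]))\Omega\|
\to\|\sin\theta P_\kappa-\pi(P_\kappa)\|_2 ,
\]
and the right side can be made arbitrarily small. Together with
(\ref{approx}) and (\ref{duh}), this proves the convergence.

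\textit{Case \textsf{II}.} Take $A_N=(\Lambda+S^z)/(2\sqrt N)$. Since
$G_n+S^z=2\sum_{m\leq n}S^z_m$, Proposition \ref{pitman} shows that $A_N$
differs from
\[
A'_N=\frac1{\sqrt N}\max_{0\leq n\leq N}\sum_{m=1}^nS^z_m
\]
by $o(1)$ in operator norm. The same is then true of their sines. Now $A'_N$
and all the $X(f)$ are functions of the commuting operators $S^z_n$, so the
remaining question is one of classical probability.

Under $\omega$, the interpolated path
$t\mapsto N^{-1/2}\sum_{m\leq Nt}S^z_m$ converges in law, in the uniform
topology, to $t\mapsto\cX(\mathbf{1}_{[0,t]})$. Indeed, the summability of the
truncated functions gives the finite-dimensional distributions. It also gives
the bound $C\ell^2$ for the fourth moment of a sum over $\ell$ consecutive
sites, and hence tightness. The same convergence holds under
$\langle\,\cdot\,\rangle_N$. To see this, discard $N^{1/4}$ sites at each end,
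which changes the path by $o(1)$, and apply Lemma \ref{compare}\,\textsf{ii)}
to the other sites. It follows that $A'_N$ and the $X(f)$ converge jointly in
law. The moments of the $X(f)$ are bounded, so
$\|(\sin\theta A'_N-P(X))\Omega\|\to\|\sin\theta\cA-P\|_2$.
\end{proof}

\section{Vanishing of the Drude weight}\label{virial}

\subsection{The virial identity}

\begin{proposition}\label{vir}
Assume that $D>0$. Let $F_N$ be self-adjoint operators with $\|F_N\|\leq1$,
which commute with $H_N$ and converge to a bounded real functional $\Phi$.
Then, for every $f\in\cT$,
\begin{equation}\label{virid}
\E\Big[\Phi\,\Big(\cX(f)\,\cX(f'')+\chi\int|f'|^2\Big)\Big]=0 .
\end{equation}
\end{proposition}

\begin{proof}
By Corollary \ref{chi}, $\chi>0$. We write $F=F_N$ and
$\gamma=\delta_T+\varepsilon$, and we keep the notation of Proposition
\ref{euler}. In this proof, $a=b+O(r)$ means that
$\limsup_N|a-b|\leq Cr$, where $C$ does not depend on $\varepsilon$, $T$ or the
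polynomials chosen below. We write $O_P(r)$ if $C$ may depend on the polynomial
$P$.

Since $F$ commutes with $H_N$, the quantity $(F\Omega,X(t)^2\Omega)$ does not
depend on the time $t$. We add its values at $t=\pm\varepsilon N$ and subtract
twice its value at $t=0$. Using (\ref{right}), we obtain the exact identity
\begin{equation}\label{exact}
2\,\mathrm{Re}\,(XF\Omega,Z\Omega)+\sum_\pm(Z_\pm\Omega F,Z_\pm\Omega)=0 .
\end{equation}
We evaluate its terms to order $\varepsilon^2$.

\textit{The quadratic terms.} We have $\|Y_T\Omega\|\leq\|Y\Omega\|\leq C$. So
(\ref{e2}) gives
\[
(Z_\pm\Omega F,Z_\pm\Omega)=\varepsilon^2(F\Omega,Y_T^2\Omega)
+O(\varepsilon^2\gamma).
\]
By Lemma \ref{wick}, $\|Y_T^2\Omega\|$ is bounded, and for every polynomial $P$
\[
(P(X)\Omega,Y_T^2\Omega)\to\E[P]\,\hs{J_T}{J_T}\int|f'|^2 .
\]
By (\ref{conv}) the same limit holds with $F$ and $\Phi$ in place of $P(X)$ and
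$P$. Hence
\begin{equation}\label{term2}
(Z_\pm\Omega F,Z_\pm\Omega)=\varepsilon^2D\,\E[\Phi]\int|f'|^2
+O(\varepsilon^2\gamma).
\end{equation}

\textit{The pairing of $Z$ with a polynomial.} Let $P$ be a polynomial in
$\cX(f_1),\dots,\cX(f_m)$. Put $\cU=\cU(\varepsilon N)$. Since
$Z\Omega=-(\cU-1)^*(\cU-1)X\Omega$, we have
\begin{equation}\label{parts}
(P(X)\Omega,Z\Omega)=-\big((\cU-1)P(X)\Omega,\,Z_+\Omega\big).
\end{equation}
Let $\dot P=iN[H_N,P(X)]$. By (\ref{XY}), $\dot P$ is the sum of the terms
obtained from $P(X)$ by replacing one factor $X(f_i)$ by $Y(f_i)$. By Lemma
\ref{wick}, $\|\dot P\Omega\|$ is bounded in $N$. Moreover,
\[
(\cU-1)P(X)\Omega=\frac1N\int_0^{\varepsilon N}\cU(s)\dot P\Omega\,ds .
\]
We insert this in (\ref{parts}) and replace $Z_+\Omega$ by
$\varepsilon Y_T\Omega$, using (\ref{e2}). We then move $\cU(s)$ to the right
and use (\ref{e1}). The result is
\[
(P(X)\Omega,Z\Omega)=-\varepsilon^2(\dot P\Omega,Y_T\Omega)
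+O_P(\varepsilon^2\gamma).
\]
Lemma \ref{wick} and Gaussian integration by parts give
\[
(\dot P\Omega,Y_T\Omega)\to\hs{j}{J_T}\sum_{i=1}^m\E[\partial_iP]\int f_i'\cdot f'
=-\frac{\hs{j}{J_T}}{\chi}\,\E[P\,\cX(f'')].
\]
Therefore
\begin{equation}\label{term1P}
(P(X)\Omega,Z\Omega)=\varepsilon^2\frac D\chi\,\E[P\,\cX(f'')]
+O_P(\varepsilon^2\gamma).
\end{equation}

\textit{The first term.} For a polynomial $P_0$, the Cauchy--Schwarz inequality
and (\ref{right}) give
\[
\|X(F-P_0(X))\Omega\|^2\leq\|(F-P_0(X))\Omega\|\,
\big(\|X^2\Omega\|+\|X^2P_0(X)\Omega\|\big).
\]
The upper limit of the right side is at most
$C\|\Phi-P_0\|_2(1+\|P_0\|_4)$. Given $\eta>0$, we can thus choose $P_0$ so
close to $\Phi$ in $L^4$ that $P=\cX(f)P_0$ satisfies
\[
\limsup_{N\to\infty}\|(XF-P(X))\Omega\|\leq\eta,\qquad
\|\cX(f)\Phi-P\|_2\leq\eta .
\]
By (\ref{e3}), replacing $XF$ by $P(X)$ in (\ref{exact}) costs
$O(\varepsilon^2\eta)$. So (\ref{term1P}) gives
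\begin{equation}\label{term1}
(XF\Omega,Z\Omega)=\varepsilon^2\frac D\chi\,\E[\Phi\,\cX(f)\cX(f'')]
+O(\varepsilon^2\eta)+O_P(\varepsilon^2\gamma).
\end{equation}

We insert (\ref{term2}) and (\ref{term1}) in (\ref{exact}) and divide by
$\varepsilon^2$. The left side of (\ref{virid}), multiplied by $D/\chi$, is
then at most $C\eta+C_P\gamma$ in absolute value. It remains to let
$T\to\infty$, then $\varepsilon\to0$, and finally $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that $D>0$. Then $\chi>0$, and Propositions \ref{limit} and \ref{vir}
give (\ref{virid}) for $\Phi=\sin(\theta\cA)$. As $\theta\to0$, the functional
$\theta^{-1}\sin(\theta\cA)$ tends to $\cA$ in $L^2$. So (\ref{virid}) also
holds for $\Phi=\cA$.

Let $K^{ab}(s,t)=K^{ba}(t,s)$ be the square integrable kernel of the second
Wiener chaos component of $\cA$, defined by
\begin{equation}
\E\Big[\cA\,\Big(\cX(f_1)\cX(f_2)-\chi\int f_1\cdot f_2\Big)\Big]
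=\sum_{a,b\in\mathcal{I}}\int_0^1\!\!\int_0^1K^{ab}(s,t)\,
f_1^a(s)f_2^b(t)\,ds\,dt .
\end{equation}
The identity (\ref{virid}) says that this expression vanishes for
$(f_1,f_2)=(f,f'')$. By polarization, and by the symmetry of the kernel,
\begin{equation}
(\partial_s^2+\partial_t^2)K^{ab}=0
\end{equation}
in the sense of distributions on $(0,1)^2$. By Weyl's lemma, each $K^{ab}$
agrees almost everywhere with a smooth function on the open square. We now show
that this is false.

In cases \textsf{I} and \textsf{III}, formula (\ref{levy}) gives
$K^{yz}(s,t)=\chi^2\sgn(t-s)$, which jumps across the diagonal.

In case \textsf{II} we may rescale so that $\chi=1$. Then $\cA$ is the maximum
of a standard Brownian motion $B$ on $[0,1]$. Let $m_t$ be the maximum of $B$
on $[0,t]$, let $\vartheta_t$ be the time at which it is attained, and let
$\phi_u$ be the centred Gaussian density of variance $u$. The Clark--Ocone
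formula \cite{Nua} reads
\[
\cA=\E[\cA]+\int_0^1\psi_t\,dB_t,\qquad
\psi_t=2\int_{m_t-B_t}^\infty\phi_{1-t}(y)\,dy .
\]
For $s<t$, the kernel $K(s,t)$ is the mean of the Malliavin derivative of
$\psi_t$ at time $s$. The Malliavin derivative of $m_t-B_t$ is
$-\mathbf{1}_{\vartheta_t<s}$, so
\[
K(s,t)=2\,\E\big[\phi_{1-t}(m_t-B_t)\,\mathbf{1}_{\vartheta_t<s}\big].
\]
The pair $(\vartheta_t,m_t-B_t)$ has the density \cite[Section 2.8]{KS}
\[
\frac{y}{\pi\,r^{1/2}(t-r)^{3/2}}\,e^{-y^2/2(t-r)},\qquad 0<r<t,\quad y>0 .
\]
Integrating over $y$ we find, for $s<t$,
\begin{equation}
K(s,t)=\sqrt{\frac{2(1-t)}{\pi^3}}\int_0^s\frac{dr}{(1-r)\sqrt{r(t-r)}} .
\end{equation}
Thus $\partial_sK(s,t)\to\infty$ as $s\uparrow t$, and $K$ is not smooth.

In all cases we have a contradiction, so $D=0$. \qed

\section{Conclusion and outlook}

We have shown that spin transport in zero field has no ballistic component, at
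any nonzero temperature, in the integrable XXX chains of any spin, in the XXZ
chain with $|\Delta|\geq1$, and in the interacting Hubbard chain. The same
holds for charge transport in the Hubbard chain at half filling. At infinite
temperature the Drude weight of the XXZ chain is positive on a dense subset of
$(-1,1)$ \cite{Pro,PI}. So the condition $|\Delta|\geq1$ in Theorem \ref{main}
cannot be replaced by $|\Delta|\geq\Delta_0$ with $\Delta_0<1$.

Integrability enters only through Propositions \ref{area} and \ref{pitman}.
The virial identity uses locality, the conservation of spin, and the absence of
static correlations between the spin and its current. It should therefore apply
to other chains with a Yangian or quantum group symmetry, once the large volume
limit of a nonlocal conserved operator has been identified.

Our argument gives no rate. It shows that the mean square of the current
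integrated up to time $t$, which is $t^2\hs{J_t}{J_t}$ per site, is $o(t^2)$.
The expected growth is $t^{4/3}$ at $\Delta=1$ and $t$ for $|\Delta|>1$
\cite{GV,Rev}, and neither is proven here. We have used a single coefficient of
the antiperiodic transfer matrix. It would be interesting to know whether the
full separated spectrum of \cite{Nic}, at spectral parameters which grow with
the length of the chain, can give quantitative bounds.

\end{document}
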